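\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\SD}{{\mathcal{D}}}
\newcommand{\SE}{{\mathcal{E}}}
\newcommand{\SW}{{\mathcal{W}}}
\newcommand{\SF}{{\mathcal{F}}}
\newcommand{\SO}{{\mathcal{O}}}
\newcommand{\Engel}{{\mathscr{E}}}
\newcommand{\FEngel}{{\mathscr{E}^f}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\NS}{{\mathbb{S}}}
\newcommand{\Op}{{\mathcal{O}p}}
\newcommand{\Rum}{{\mathsf{D}}}
\newcommand{\Nil}{{\operatorname{Nil}}}
\newcommand{\Gr}{{\operatorname{Gr}}}
\newcommand{\Hom}{{\operatorname{Hom}}}
\newcommand{\vol}{{\operatorname{vol}}}
\newcommand{\bX}{{\mathbf{X}}}
\newcommand{\bY}{{\mathbf{Y}}}
\newcommand{\bR}{{\mathbf{R}}}
\newcommand{\bT}{{\mathbf{T}}}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
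\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}

\begin{document}

\title{Approximation by Engel structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 58A30. Secondary: 58A17, 57R30.}
\keywords{Engel structures, $h$--principle, foliations, Heisenberg group}

\begin{abstract}
We determine which plane fields on a closed $4$-manifold are $C^1$--limits of Engel structures. In particular, we obtain an Engel counterpart of the Eliashberg--Thurston theorem: an oriented and cooriented $2$--dimensional foliation is such a limit if and only if its tangent and normal Euler classes vanish. This follows from a parametric and relative $h$--principle that is $C^1$--close and that remains valid when the planes are required to be Lagrangian or complex. As applications, we classify Lagrangian and complex Engel structures up to homotopy, and we deform contact foliations smoothly into Engel structures.
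\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected $4$-manifold and $\SD\subset TM$ a smooth $2$--plane field. The Lie bracket defines its \emph{first curvature}
$$\kappa(\SD):\Lambda^2\SD\longrightarrow TM/\SD.$$
If $\kappa(\SD)$ has no zeroes, $\SD$ is \emph{nowhere integrable}. Then $\SE=[\SD,\SD]$ has rank $3$ and there is a \emph{second curvature}
$$\mu(\SD):\SD\otimes\SE/\SD\longrightarrow TM/\SE.$$
If $\mu(\SD)$ has no zeroes either, $\SD$ is an \emph{Engel structure}. At the opposite extreme we find foliations, for which $\kappa\equiv0$, and \emph{contact foliations} \cite{CPPfol}, for which $\mu\equiv0$: there $\SE$ is integrable and $\SD$ is a contact structure on each leaf.

In dimension $3$, the two extremes are linked by the theorem of Y.~Eliashberg and W.~Thurston \cite{ET}: apart from the foliation of $\NS^2\times\NS^1$ by spheres, every cooriented smooth foliation by surfaces of a closed oriented $3$-manifold is a $C^0$--limit of contact structures. This article studies the corresponding problem in Engel topology.

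The known constructions of Engel structures on general $4$-manifolds are far from perturbative. T.~Vogel \cite{Vo} used round handle decompositions to show that every parallelisable $4$-manifold is Engel. R.~Casals, J.L.~P\'erez, \'A.~del Pino and F.~Presas \cite{CPPP} realised every formal class by making the plane field turn very fast along a line field. The two classes of Engel structures that were subsequently classified, the \emph{loose} ones of Casals, del Pino and Presas \cite{CPP} and the \emph{overtwisted} ones of del Pino and Vogel \cite{PV}, are defined by the presence of a large amount of turning. These methods give no control on first derivatives, and they do not respect pointwise constraints on the planes.

Convex integration does give such control when it applies, and it applies to many classes of distributions \cite{McD,MP,MA,JZ}. However, the Engel relation is not ample \cite{MA}. One could therefore hope to find rigidity among the Engel structures that satisfy some first order condition, or among those compatible with a symplectic or complex structure. The latter were studied by Z.~Zhao \cite{ZhC,ZhL} and by N.~Pia and G.~Placini \cite{PP}. We will show that the Engel condition is flexible in all of these settings.

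\subsection{Main Results}

A \emph{constraint} is a smooth subbundle $Z$ of the fibre bundle $\Gr_2(TM)\longrightarrow M$. At a plane $D\subset T_pM$, its vertical tangent space $T^v_DZ$ is a subspace of $\Hom(D,T_pM/D)$.

\begin{definition}\label{def:admissible}
A constraint $Z$ is \textbf{admissible} if, for every $D\in Z$ and all non-zero $v\in D$ and $a\in(T_pM/D)^*$, there is $B\in T^v_DZ$ with $a(Bv)\neq0$.
\end{definition}

The whole Grassmannian is admissible. So are the Lagrangian planes of a non-degenerate $2$--form, for which $T^v_DZ$ is the space of symmetric bilinear forms on $D$, and the complex lines of an almost complex structure, for which it is the space of complex linear maps. Throughout the article $Z$ is an admissible constraint, and its sections are called plane fields \emph{in} $Z$.

\begin{theorem}\label{thm:closure}
A plane field $\SD$ in $Z$ is a $C^1$--limit of Engel structures in $Z$ if and only if:
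\begin{itemize}
\item[(a)] the bundle $\SD\otimes\det(TM)$ has a nowhere vanishing section, and
\item[(b)] $\kappa(\SD)$ is a uniform limit of nowhere vanishing sections of $\Hom(\Lambda^2\SD,TM/\SD)$.
\end{itemize}
\end{theorem}

For a foliation both conditions are topological:

\begin{corollary}\label{cor:ET}
An oriented and cooriented $2$--dimensional foliation of $M$ is a $C^1$--limit of Engel structures if and only if the Euler classes of its tangent and normal bundles vanish. If the leaves are Lagrangian or complex, the Engel structures can be chosen to be so too.
\end{corollary}

Theorem \ref{thm:closure} is deduced from an $h$--principle. A \emph{formal Engel structure} is a triple $(\SD,\nu,\eta)$. Here $\SD$ is a plane field and $\nu:\Lambda^2\SD\longrightarrow TM/\SD$ is a nowhere vanishing morphism, whose image we write as $\SE/\SD$. The last entry is a nowhere vanishing morphism $\eta:\SD\otimes\SE/\SD\longrightarrow TM/\SE$.

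\begin{theorem}\label{thm:main}
Let $K$ be a compact manifold, $A\subset K\times M$ a closed subset, and $\varepsilon>0$. Let $\SD$ be a $K$--family of nowhere integrable plane fields in $Z$, and $(\SD,\kappa(\SD),\eta)$ a family of formal Engel structures with $\eta=\mu(\SD)$ near $A$.

Then there is a homotopy of formal Engel structures $(\SD_s,\kappa(\SD_s),\eta_s)_{s\in[0,1]}$ in $Z$, starting at the given family and constant near $A$, such that:
\begin{itemize}
\item[-] $\SD_s$ is $\varepsilon$--close to $\SD$ in the $C^1$--norm for all $s$,
\item[-] $\eta_1=\mu(\SD_1)$. In particular, $\SD_1$ is a family of Engel structures.
\end{itemize}
\end{theorem}

The Engel condition has order two, and $C^1$ cannot be replaced by $C^2$ (Subsection \ref{ssec:C2}). Write $\Engel(M,Z)$ and $\FEngel(M,Z)$ for the spaces of Engel and formal Engel structures in $Z$.

\begin{theorem}\label{thm:whe}
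The inclusion $\Engel(M,Z)\longrightarrow\FEngel(M,Z)$ is a weak homotopy equivalence.
\end{theorem}

For the whole Grassmannian, this says that the tight classes discussed in \cite{CPP} do not exist. Our main interest is in the constrained cases, where the plane field may depend on as few as two functions:

\begin{corollary}\label{cor:examples}
Let $J$ be an almost complex structure and $\omega$ a non-degenerate $2$--form on $M$.
\begin{itemize}
\item[(a)] $M$ admits a $J$--invariant Engel structure if and only if $c_1(J)=0$ and $\chi(M)=0$. In that case, the space of these structures is weakly equivalent to $\operatorname{Map}(M,U(2))$.
\item[(b)] $M$ admits an $\omega$--Lagrangian Engel structure if and only if $2c_1(\omega)=0$ and $\chi(M)=0$.
\end{itemize}
\end{corollary}

For integrable $J$, the existence statement in (a) is the theorem of Pia and Placini \cite{PP}. Homogeneous examples of both kinds were classified in \cite{ZhC,ZhL}.

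For contact foliations, approximation can be improved to smooth deformation:

\begin{theorem}\label{thm:contactFoliation}
Let $\SD$ be a contact foliation in $Z$. There is a smooth path $(\SD_t)_{t\in[0,1]}$ in $Z$, with $\SD_0=\SD$ and $\SD_t$ Engel for $t>0$, if and only if $\SD\otimes\det(TM)$ has a nowhere vanishing section.
\end{theorem}

We do not know whether Corollary \ref{cor:ET} holds in the $C^\infty$--topology.

Let us describe the idea of the proof. Under oscillations that have the same frequency in all directions, $\mu$ changes to leading order by the gradient of a function along $\SD$. Its zeroes then behave like critical points, which cannot be removed. We oscillate instead at the anisotropic scale of the Heisenberg group. At that scale $\mu$ behaves like a divergence-free Legendrian vector field in a contact $3$-manifold. Such fields can be concentrated near Legendrian knots, and knots, unlike curves in the plane, can be made disjoint.

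The linear operator that appears is the middle differential of M.~Rumin's complex \cite{Ru}. The use of disjoint thin tubes to prescribe an average is borrowed from the Mikado flows of S.~Daneri and L.~Sz\'ekelyhidi \cite{DS}. Correcting a formal solution one chart and one direction at a time is the scheme of M.~Gromov's convex integration \cite{Gr,EM}.

Section \ref{sec:preliminaries} introduces the Heisenberg model and the wiggles that we insert in it. Section \ref{sec:main} proves Theorems \ref{thm:closure}, \ref{thm:main} and \ref{thm:whe}, treating first $\kappa$ (Subsection \ref{ssec:reduction}) and then $\mu$ (Subsections \ref{ssec:model} and \ref{ssec:insertion}). The corollaries and Theorem \ref{thm:contactFoliation} are proven in Section \ref{sec:app}. Section \ref{sec:appendix} presents two situations in which flexibility fails.

\section{Engel structures and wiggles}\label{sec:preliminaries}

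We fix a Riemannian metric on $M$. All objects are smooth, and spaces of sections carry the $C^\infty$--topology. Parameter manifolds may have boundary. For $K$--families, exterior derivatives, brackets and $C^1$--norms are taken along $M$, and estimates are uniform in $K$. We write $\|\cdot\|$ for the supremum norm, $\Op(A)$ for an unspecified neighbourhood of $A$, and $e_1,e_2$ for the standard basis of $\R^2$.

\subsection{Formal data and constraints}

Let $(\SD,\nu,\eta)$ be a formal Engel structure. The kernel of $\eta$ determines a line field $\SW\subset\SD$. The maps $\nu$ and $\eta$ amount to isomorphisms $\det(\SD)\cong\SE/\SD$ and $\det(\SE/\SW)\cong TM/\SE$, so our definition agrees with the one in \cite{CPP}. The metric identifies each real line bundle with its dual, and hence
\begin{equation}\label{eq:bundle}
\Hom(\SD\otimes\SE/\SD,TM/\SE)\cong\SD^*\otimes\det(TM/\SD)\cong\SD\otimes\det(TM).
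\end{equation}
Thus $\eta$ is a section of a bundle that depends only on $\SD$. Any homotopy of $(\SD,\nu)$ lifts, by parallel transport, to a homotopy of $\eta$ that is constant wherever the former is.

Definition \ref{def:admissible} will be used in the following two forms. For non-zero $v$ and $a$:
\begin{itemize}
\item[(Z1)] the map $T^v_DZ\longrightarrow T_pM/D$, $B\longmapsto Bv$, is onto;
\item[(Z2)] the map $T^v_DZ\longrightarrow D^*$, $B\longmapsto a\circ B$, is onto.
\end{itemize}

\subsection{Heisenberg charts}\label{ssec:charts}

Near any point of $K\times M$, we can choose coordinates $(x_1,x_2,y_1,y_2)$ on $M$ in which a given family $\SD$, and every family $C^0$--close to it, is spanned by vector fields
\begin{equation}\label{eq:graph}
X_i=\partial_{x_i}+f_i^1\partial_{y_1}+f_i^2\partial_{y_2},\qquad i=1,2.
\end{equation}
Writing $f_i=(f_i^1,f_i^2)$, the first curvature becomes the $\R^2$--valued function $\kappa=X_1f_2-X_2f_1$. For the second curvature we need a different type of chart.

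\begin{definition}
Let $\SD$ be a $K$--family of nowhere integrable plane fields. A \textbf{Heisenberg chart} over an open set $U\subset K\times M$ consists of a $1$--form $\alpha$ with $\ker\alpha=\SE$ and a map $\Phi=(x,y,z):U\longrightarrow\R^3$. We require that $\beta=dz-y\,dx$ vanishes on $\SD$, and that $d\beta=dx\wedge dy$ is nowhere zero on $\SD$.
\end{definition}

\begin{lemma}\label{lem:charts}
Let $\SD$ be a $K$--family of nowhere integrable plane fields. There are a finite open cover $\{U_i\}$ of $K\times M$ and $\varepsilon_0>0$ such that every family that is $\varepsilon_0$--close to $\SD$ in the $C^1$--norm is nowhere integrable and has a Heisenberg chart over each $U_i$.
\end{lemma}

\begin{proof}
Fix $u_0\in K\times M$ and coordinates as in (\ref{eq:graph}) centred there. We may assume that $f_1=f_2=0$ and $dy_1([X_1,X_2])\neq0$ at $u_0$. Let $z$ solve $X_1z=0$ with $z=y_1$ on $\{x_1=0\}$, and set $x=x_2$ and $y=X_2z$. Then $\beta$ vanishes on $X_1$ and $X_2$, and
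$$d\beta(X_1,X_2)=-dz([X_1,X_2]).$$
Since $dz=dy_1$ at $u_0$, this function has no zeroes on the closure of a small contractible neighbourhood $U$. It depends continuously, in the $C^0$--norm, on $X_1$ and $X_2$ in the $C^1$--norm, because $dz$ is computed from the linearised flow of $X_1$. The same construction therefore works over $U$ for all $C^1$--close families. The form $\alpha$ exists because $U$ is contractible. We conclude by compactness.
\end{proof}

In a Heisenberg chart $\beta$ does not vanish on $\SE$, so $(dx,dy,\beta,\alpha)$ is a coframe. Let $(\bX,\bY,\bR,\bT)$ be the dual frame. Then $\SD=\langle\bX,\bY\rangle$ and $\SE=\langle\bX,\bY,\bR\rangle$. We identify a morphism $\eta$ with the $\R^2$--valued function $-\big(\alpha(\eta(\bX\otimes\bR)),\alpha(\eta(\bY\otimes\bR))\big)$. With this convention,
\begin{equation}\label{eq:mu}
\mu(\SD)=\big(d\alpha(\bX,\bR),\,d\alpha(\bY,\bR)\big).
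\end{equation}

\subsection{The nilmanifold}\label{ssec:nil}

Let $\Nil$ be the quotient of $\R^3$ by the group of maps
$$(x,y,z)\longmapsto(x+i,\;y+j,\;z+jx+l),\qquad i,j,l\in\Z.$$
It is a circle bundle of Euler number $\pm1$ over the $(x,y)$--torus, so $H^1(\Nil;\R)$ is spanned by $dx$ and $dy$. The contact form $\beta=dz-y\,dx$ descends to $\Nil$, and $\vol=dx\wedge dy\wedge\beta$ has total mass one. The frame dual to $(dx,dy,\beta)$ is
$$X=\partial_x+y\partial_z,\qquad Y=\partial_y,\qquad R=\partial_z.$$
For each positive integer $N$, the dilation $\delta_N(x,y,z)=(Nx,Ny,N^2z)$ descends to a covering map of $\Nil$.

We identify a pair of functions $(\omega_1,\omega_2)$ with the form $\omega_1dx+\omega_2dy$. The differential of a $1$--form $\gamma=a\,dx+b\,dy+c\,\beta$ is
\begin{equation}\label{eq:dgamma}
d\gamma=(Xb-Ya+c)\,dx\wedge dy+(Xc-Ra)\,dx\wedge\beta+(Yc-Rb)\,dy\wedge\beta.
\end{equation}
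For $\varphi=(a,b):\Nil\longrightarrow\R^2$, Rumin's operator is defined by
$$\Rum\varphi=(Xc-Ra,\;Yc-Rb),\qquad\text{where } c=Ya-Xb.$$
With this choice of $c$ we have $d\gamma=\Rum\varphi\wedge\beta$. Under $\delta_N$, derivatives along $X$ and $Y$ scale by $N$, and derivatives along $R$ by $N^2$. Hence, for a fixed function $t$, the map $\psi=N^{-2}\,t\cdot(\varphi\circ\delta_N)$ satisfies
\begin{equation}\label{eq:scaling}
\Rum\psi=t\cdot(\Rum\varphi)\circ\delta_N+O(N^{-1}),\qquad R\psi=t\cdot(R\varphi)\circ\delta_N+O(N^{-2}).
\end{equation}

\subsection{Systems of wiggles}

Both curvatures are locally $\R^2$--valued functions. The following device changes the average of such a function without creating zeroes.

\begin{definition}
Let $\Sigma$ be a closed manifold, and let $E$ be one of the sets $\{\pm e_1\}$, $\{\pm e_2\}$ or $E_0=\{\pm e_1,\pm e_2\}$. A \textbf{system of wiggles} on $\Sigma$ with labels in $E$ consists of a finite cover of $\R^2\setminus\{0\}$ by open cones $G_j\subset\R^2\setminus\{0\}$ and of maps $\omega_{j,e}:\Sigma\longrightarrow\R^2$, $e\in E$, such that:
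\begin{itemize}
\item[-] the supports of the $\omega_{j,e}$ are pairwise disjoint,
\item[-] $\omega_{j,e}$ takes no value in $-G_j$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:weights}
Fix a system of wiggles. Let $P$ be a manifold, $\eta:P\longrightarrow\R^2\setminus\{0\}$ a map, and $v:P\longrightarrow\R^2$ a compactly supported map. Then there are compactly supported functions $t_{j,e}:P\longrightarrow[0,\|v\|]$ such that:
\begin{itemize}
\item[(i)] $\sum t_{j,e}\,e$ is the orthogonal projection of $v$ to the span of $E$,
\item[(ii)] $\eta(u)+s\sum t_{j,e}(u)\,\omega_{j,e}(\sigma)\neq0$ for all $u\in P$, $\sigma\in\Sigma$ and $s\in[0,1]$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\{\rho_j\}$ be a partition of unity subordinate to $\{G_j\}$. Let $\chi:P\longrightarrow[0,1]$ be compactly supported and equal to $1$ on the support of $v$. Set
$$t_{j,e}=\tfrac12\,\rho_j(\eta)\,\big(\|v\|\,\chi+\langle v,e\rangle\big).$$
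Summing over $j$ and over opposite labels gives (i). In (ii), at most one term of the sum is non-zero. For that term $\eta(u)\in G_j$, so $\omega_{j,e}(\sigma)$ is not a negative multiple of $\eta(u)$.
\end{proof}

We call the $t_{j,e}$ the \emph{weights} of $(\eta,v)$. By compactness, the expression in (ii) is bounded away from zero over their supports. It can therefore absorb small errors supported there.

From now on, $G_1,G_2,G_3$ are open sectors of angle $5\pi/6$ covering $\R^2\setminus\{0\}$, and $O_j=\R^2\setminus(-\overline{G_j})$. Each $O_j$ is an open sector of angle larger than $\pi$, so every $e\in E_0$ is a sum of two vectors of $O_j$. Multiplying these vectors by disjointly supported non-negative functions of mean one, we obtain:

\begin{lemma}\label{lem:circle}
There is a system of wiggles on $\R/\Z$, with labels in $E_0$, such that $\omega_{j,e}$ has mean $e$. \hfill$\Box$
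\end{lemma}

\subsection{Legendrian tubes}

The next statement is the geometric core of the article.

\begin{proposition}\label{prop:tubes}
There are a system of wiggles on $\Nil$, with labels in $E_0$, and maps $\varphi_{j,e}:\Nil\longrightarrow\R^2$ such that
$$\Rum\varphi_{j,e}=\omega_{j,e}-e.$$
\end{proposition}

\begin{proof}
Let $I(w_1,w_2)=(-w_2,w_1)$. We first construct twelve Legendrian knots. The set $O_j$ is open and connected, and its convex hull is $\R^2$. By the basic lemma of convex integration \cite{Gr,EM}, such a set contains a smooth loop with any prescribed mean. Choose a loop in $I^{-1}O_j$ with mean $I^{-1}e$. It is the velocity of a closed immersed curve in the $(x,y)$--torus, in the homology class $(m,n)=I^{-1}e$.

Lift this curve using $\dot z=y\dot x$. If its initial abscissa is $x_0$, the lift closes up in $\Nil$ exactly when $\int y\,dx-nx_0$ is an integer. Translating the curve by $(x',y')$ adds $my'-nx'$ to this number, so we can arrange that it is. We obtain closed immersed Legendrian curves $L_{j,e}$. A Legendrian immersion of a closed $1$-manifold in a contact $3$-manifold can be $C^\infty$--approximated by Legendrian embeddings. We may thus assume that the $L_{j,e}$ are embedded and pairwise disjoint. The homology classes of their projections are unchanged, and their velocities, written in the frame $(X,Y)$, still lie in $I^{-1}O_j$.

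Next we thicken each knot $L=L_{j,e}$. By the Legendrian neighbourhood theorem \cite[Section 2.5]{Ge}, it has a neighbourhood $\NS^1\times\mathbb{D}^2$, with coordinates $(\theta,r_1,r_2)$, in which
$$L=\NS^1\times\{0\},\qquad\ker\beta=\ker(\cos\theta\,dr_1-\sin\theta\,dr_2).$$
Let $\Omega=h(r_1,r_2)\,dr_1\wedge dr_2$, where $h$ is supported near $0$, does not change sign, and is normalised so that $\int\vartheta\wedge\Omega=\int_L\vartheta$ for all closed $1$--forms $\vartheta$. Define $W$ by $\iota_W\vol=\Omega$. Then $W$ is a non-negative multiple of the field $\pm\partial_\theta$ that orients $L$. This field is Legendrian throughout the neighbourhood, so $W=w_1X+w_2Y$ and
$$\Omega=\omega_{j,e}\wedge\beta,\qquad\text{where }\omega_{j,e}=I(w_1,w_2).$$
If the supports of the functions $h$ are small enough, the $\omega_{j,e}$ have disjoint supports and take values in $O_j\cup\{0\}$. Hence they form a system of wiggles.

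Taking $\vartheta=dx$ and $\vartheta=dy$ shows that $(w_1,w_2)$ has mean $I^{-1}e$, so $\omega_{j,e}$ has mean $e$. The forms $\Omega$, $dx\wedge\beta$ and $dy\wedge\beta$ are closed. Therefore $(\omega_{j,e}-e)\wedge\beta$ is closed, and it pairs trivially with $dx$ and $dy$. By Poincar\'e duality it equals $d\gamma$ for some $\gamma=a\,dx+b\,dy+c\,\beta$. Equation (\ref{eq:dgamma}) forces $c=Ya-Xb$ and $\Rum(a,b)=\omega_{j,e}-e$.
\end{proof}

\section{The $C^1$--close $h$--principle}\label{sec:main}

\subsection{Reduction to nowhere integrable plane fields}\label{ssec:reduction}

The condition $\kappa\neq0$ is ample, so it can be achieved by classical convex integration. We give the argument because Theorem \ref{thm:closure} requires a $C^1$--estimate.

\begin{proposition}\label{prop:reduction}
Let $\SD$ be a $K$--family of plane fields in $Z$. There is a constant $C$ with the following property. Let $\nu:\Lambda^2\SD\longrightarrow TM/\SD$ be nowhere vanishing and equal to $\kappa(\SD)$ on $\Op(A)$, for some closed $A\subset K\times M$. Then there is a homotopy $(\SD_s,\nu_s)$ of $(\SD,\nu)$, constant on $\Op(A)$, such that:
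\begin{itemize}
\item[-] $\SD_s$ is in $Z$, $\nu_s$ is nowhere vanishing, and $\nu_1=\kappa(\SD_1)$,
\item[-] the $C^1$--distance from $\SD_s$ to $\SD$ is at most $C\,\|\kappa(\SD)-\nu\|$.
\end{itemize}
\end{proposition}

\begin{proof}
Cover $K\times M$ by finitely many open sets $U_i$, each relatively compact in a chart of the form (\ref{eq:graph}). Choose compactly supported functions $\chi_i:U_i\longrightarrow[0,1]$ such that the sets $\{\chi_i=1\}$ cover $K\times M$. By (Z1), the function $f_2$ is a fibrewise submersion on $Z$ near the graph of $\SD$ over $\overline{U_i}$. Lift $e_1$ and $e_2$ to vertical vector fields on $Z$. The time-one flows of their linear combinations give a smooth map $(D,g)\longmapsto D^g\in Z$, defined for $D$ near that graph and $g\in\R^2$ small, with
$$D^0=D,\qquad f_2(D^g)=f_2(D)+g.$$
None of these choices depends on $\nu$.

We treat the charts one at a time, writing $(\SD,\nu)$ for the current pair and $\Delta=\kappa(\SD)-\nu$ for its defect. Take the wiggles of Lemma \ref{lem:circle} and periodic primitives $\psi_{j,e}$ of $\omega_{j,e}-e$. Let $t_{j,e}$ be the weights of $(\nu,\chi_i\Delta)$ on $P=U_i\setminus A$, and set
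$$\SD_s=\SD^{sg},\qquad g=N^{-1}\sum t_{j,e}\,\psi_{j,e}(Nx_1).$$
The functions $f_1$ and $f_2$ change by $O(N^{-1})$, and so do their derivatives in all coordinate directions other than $x_1$. Since $X_1x_1=1$ and $X_2x_1=0$,
$$\kappa(\SD_s)=\kappa(\SD)+s\sum t_{j,e}\,\omega_{j,e}(Nx_1)-s\chi_i\Delta+O(N^{-1}).$$
In the trivialisation given by the chart, define
$$\nu_s=\kappa(\SD_s)-(1-s\chi_i)\Delta=\nu+s\sum t_{j,e}\,\omega_{j,e}(Nx_1)+O(N^{-1}).$$
By Lemma \ref{lem:weights}, it has no zeroes if $N$ is large. The homotopy is compactly supported in $P$, and it multiplies the defect by $1-\chi_i$. After the last chart the defect is zero.

For $N$ large, each step is arbitrarily $C^0$--small, so it at most doubles the norm of the defect measured with the metric. Its $C^1$--size is bounded by a fixed multiple of $\|\Delta\|$, because the weights are. The estimate follows.
\end{proof}

\subsection{The model problem}\label{ssec:model}

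We now solve the problem for the second curvature on $\Nil$, with parameters. The operators $\Rum$ and $R$ act only on the $\Nil$ variable. The bound on $R\varphi$ is what will yield $C^1$--closeness.

\begin{proposition}\label{prop:model}
Let $P$ be a manifold, $\eta:P\longrightarrow\R^2\setminus\{0\}$ a map, $v:P\longrightarrow\R^2$ a compactly supported map, and $\varepsilon>0$. Then there are a map $\varphi:P\times\Nil\longrightarrow\R^2$ and a homotopy $\zeta_s:P\times\Nil\longrightarrow\R^2\setminus\{0\}$, both compactly supported, such that
$$\zeta_0=\eta,\qquad\zeta_1=\eta+v+\Rum\varphi,\qquad\|R\varphi\|<\varepsilon.$$
\end{proposition}

\begin{proof}
Consider pairs $(\varphi,\zeta)$ of maps on $P\times\Nil$, with $\zeta$ nowhere zero, that agree with $(0,\eta)$ outside a compact set. The defect of such a pair is
$$\Delta=\eta+v+\Rum\varphi-\zeta.$$
We start from $(0,\eta)$, whose defect is $v$, and we remove the defect in three steps of the following kind.

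Suppose that we are given a system of wiggles on $\Nil$ and maps $\varphi_{j,e}$ with
$$\Rum\varphi_{j,e}=\omega_{j,e}-e+\varrho_{j,e},$$
for some error terms $\varrho_{j,e}$. Let $t_{j,e}$ be the weights of $(\zeta,\Delta)$ on $P\times\Nil$, and set
\begin{align*}
\varphi'&=\varphi+N^{-2}\sum t_{j,e}\cdot(\varphi_{j,e}\circ\delta_N),\\
\Delta'&=\Delta-\sum t_{j,e}\,e+\sum t_{j,e}\cdot(\varrho_{j,e}\circ\delta_N),\\
\zeta'&=\eta+v+\Rum\varphi'-\Delta'.
\end{align*}
By (\ref{eq:scaling}), $\zeta'=\zeta+\sum t_{j,e}\cdot(\omega_{j,e}\circ\delta_N)+O(N^{-1})$. For $N$ large, Lemma \ref{lem:weights} shows that the linear homotopy from $\zeta$ to $\zeta'$ has no zeroes. Thus $(\varphi',\zeta')$ is a new pair, with defect $\Delta'$. Again by (\ref{eq:scaling}),
\begin{equation}\label{eq:cost}
\|R\varphi'-R\varphi\|\leq\|\Delta\|\sum\|R\varphi_{j,e}\|+O(N^{-2}).
\end{equation}

The tubes alone would remove the defect in one step, but at a cost comparable to $\|v\|$ in (\ref{eq:cost}). We therefore begin with two steps that cost nothing and make the defect small. Fix four non-negative functions $h_{j,\pm}$, $j=1,2$, on $\R/\Z$, with mean one and disjoint supports. Let $\tau\in(0,1)$ be a constant to be chosen.

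\emph{First step.} For $e=\pm e_1$, set
$$\omega_{j,e}=h_{j,\pm}(x)\,\big(e+(-1)^j\tau e_2\big).$$
As the $j$th cone, take the complement of the two closed rays spanned by $-(\pm e_1+(-1)^j\tau e_2)$. The two cones cover $\R^2\setminus\{0\}$, so this is a system of wiggles with labels in $\{\pm e_1\}$. A function $b(x)$ satisfies $\Rum(0,b)=-b''e_1$. We can therefore find $\varphi_{j,e}$, depending only on $x$, with $\Rum\varphi_{j,e}=(h_{j,\pm}-1)\,e$. Then $R\varphi_{j,e}=0$ and $\|\varrho_{j,e}\|=\tau\|h_{j,\pm}\|$. After this step the defect is $\langle v,e_2\rangle e_2+O(\tau)$.

\emph{Second step.} Exchange the roles of $(x,e_1)$ and $(y,e_2)$, using that $\Rum(a,0)=a''e_2$ for a function $a(y)$. After this step the defect has norm at most $C\tau$. The constant $C$ depends on $\|v\|$ and on the $h_{j,\pm}$, but not on $\tau$ or on the two frequencies used so far.

\emph{Third step.} Use the system of Proposition \ref{prop:tubes}. Its labels span $\R^2$ and its error terms vanish, so the new defect is zero.

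By (\ref{eq:cost}), the final map satisfies $\|R\varphi\|\leq C'\tau$, with $C'$ independent of $\tau$, up to three terms that tend to zero as the respective frequencies grow. Choose $\tau$ with $C'\tau<\varepsilon$, and then choose the three frequencies in order. The concatenation of the three linear homotopies, smoothly reparametrised, is $\zeta_s$.
\end{proof}

\subsection{Inserting the model}\label{ssec:insertion}

Let $\SD$ be a $K$--family of nowhere integrable plane fields in $Z$, with a Heisenberg chart $(\alpha,\Phi)$ over $U$. Let $U'\subset U$ be open and relatively compact. Given a function $g$ on $U\times\Nil$ and a positive integer $N$, we write
$$\widehat g(u)=g\big(u,[\delta_N\Phi(u)]\big),$$
where $[\,\cdot\,]$ is the projection $\R^3\longrightarrow\Nil$. If $d_M$ denotes the differential along $M$ in the first variable, the chain rule reads
\begin{equation}\label{eq:chain}
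d\widehat g=\widehat{d_Mg}+N\big(\widehat{Xg}\,dx+\widehat{Yg}\,dy\big)+N^2\,\widehat{Rg}\,\beta.
\end{equation}

We will need to differentiate error terms, so we record their form. We write $\SO(N^{-k})$ for an expression $N^{-k}\widehat g$, where $g$ is a smooth function on $\overline{U'}\times\Nil$ that may also depend smoothly on $s\in[0,1]$ and on $1/N$, up to and including $1/N=0$. The same notation is used for tensors with such coefficients. By (\ref{eq:chain}),
\begin{equation}\label{eq:rule}
f=\SO(N^{-k})\quad\Longrightarrow\quad df=\SO(N^{1-k})+\SO(N^{2-k})\,\beta.
\end{equation}

\begin{proposition}\label{prop:insertion}
There is a constant $C$, depending on $\SD$, $Z$, the chart and $U'$, with the following property. Let $\varphi:U'\times\Nil\longrightarrow\R^2$ be compactly supported. For all large $N$ there is a homotopy $(\SD_s)_{s\in[0,1]}$ of nowhere integrable plane fields in $Z$, starting at $\SD$, such that:
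\begin{itemize}
\item[(i)] it is constant outside the projection to $U'$ of the support of $\varphi$,
\item[(ii)] the $C^1$--distance from $\SD_s$ to $\SD$ is at most $C\,\|R\varphi\|+O(N^{-1})$,
\item[(iii)] $\mu(\SD_s)=\mu(\SD)+s\,\widehat{\Rum\varphi}+\SO(N^{-1})$.
\end{itemize}
In (iii), $\mu(\SD_s)$ is written in a trivialisation that depends smoothly on $s$, and that agrees with the one of the chart for $s=0$ and outside the set in (i).
\end{proposition}

\begin{proof}
Write $\varphi=(a,b)$ and $c=Ya-Xb$, and define a $1$--form on $U$ by
$$\gamma=N^{-2}\big(\widehat a\,dx+\widehat b\,dy\big)+N^{-1}\,\widehat c\,\beta.$$
We compute $d\gamma$ using (\ref{eq:chain}). The multiples of $dx\wedge dy$ of order $N^{-1}$ cancel by the choice of $c$, as in (\ref{eq:dgamma}). What remains is
\begin{equation}\label{eq:dgammaN}
d\gamma=\big(\widehat{\Rum\varphi}+\SO(N^{-1})\big)\wedge\beta+\SO(N^{-2}).
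\end{equation}

\emph{The plane field.} We look for $\SD_s$ inside $\ker(\alpha+s\gamma)$. Any plane near $\SD(u)$ is spanned by vectors
$$\bX_s=\bX+p_1\bR+q_1\bT,\qquad\bY_s=\bY+p_2\bR+q_2\bT,$$
with $p,q\in\R^2$. By (Z2), applied to the covector $\alpha$, the function $q$ is a fibrewise submersion on $Z$ along $\SD$. Hence there is a smooth function $p(u,q)$, defined for $u\in\overline{U'}$ and $q$ small, such that $p(u,0)=0$ and the plane with coordinates $(p(u,q),q)$ lies in $Z$. It is chosen independently of $\varphi$. The form $\alpha+s\gamma$ vanishes on this plane exactly when
$$q+sN^{-2}\,\widehat\varphi+sN^{-1}\,\widehat c\;p(u,q)=0.$$
Substitute $q=N^{-2}q'$ and regard the point of $\Nil$ as a free variable. The equation becomes
$$q'+s\varphi+sN^{-1}c\cdot N^2p(u,N^{-2}q')=0.$$
The function $N^2p(u,N^{-2}q')$ is smooth up to $1/N=0$. By the implicit function theorem and compactness, for $N$ large there is a unique solution near $-s\varphi$, and it is smooth in all the variables. This defines $\SD_s$, with
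$$q=-sN^{-2}\,\widehat\varphi+\SO(N^{-3}),\qquad p=\partial_qp(u,0)\,q+\SO(N^{-4}).$$
Uniqueness gives (i) and $\SD_0=\SD$. By (\ref{eq:chain}) and (\ref{eq:rule}),
$$dq=-s\,\widehat{R\varphi}\,\beta+\SO(N^{-1}),\qquad dp=\partial_qp(u,0)\,dq+\SO(N^{-2}),$$
which gives (ii).

\emph{The first curvature.} The form $\beta_s=\beta-p_1dx-p_2dy$ vanishes on $\SD_s$. By (\ref{eq:rule}),
$$d\beta_s=dx\wedge dy+\SO(N^{-1})+\SO(1)\wedge\beta.$$
The restriction of $\beta$ to $\SD_s$ is $\SO(N^{-2})$, so $d\beta_s(\bX_s,\bY_s)=1+\SO(N^{-1})$. In particular, $\SD_s$ is nowhere integrable. Using (\ref{eq:dgammaN}) and $d\alpha(\bX,\bY)=0$, we find in the same way that
$$\lambda=\frac{(d\alpha+s\,d\gamma)(\bX_s,\bY_s)}{d\beta_s(\bX_s,\bY_s)}=\SO(N^{-2}).$$
Set $\alpha_s=\alpha+s\gamma-\lambda\beta_s$. It is nowhere zero, and both $\alpha_s$ and $d\alpha_s$ vanish on $\SD_s$. Therefore $[\SD_s,\SD_s]=\ker\alpha_s$.

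\emph{The second curvature.} By (\ref{eq:rule}), $d\lambda=\SO(N^{-1})+\SO(1)\beta$. The last term is not small, but $\beta\wedge\beta_s=\SO(N^{-2})$. It follows that
$$d(\lambda\beta_s)=d\lambda\wedge\beta_s+\lambda\,d\beta_s=\SO(N^{-1}),$$
and then (\ref{eq:dgammaN}) yields
$$d\alpha_s=d\alpha+s\,\widehat{\Rum\varphi}\wedge\beta+\SO(N^{-1}).$$
We trivialise $\mu(\SD_s)$ as in Subsection \ref{ssec:charts}, using the coframe $(dx,dy,\beta_s,\alpha_s)$. Its dual frame differs from $(\bX,\bY,\bR,\bT)$ by $\SO(N^{-1})$, so (iii) follows from (\ref{eq:mu}).
\end{proof}

Note that $p$ does not contribute to the leading term of $\mu(\SD_s)$. This is the reason why the constraint $Z$ is harmless.

\subsection{Proof of Theorems \ref{thm:closure}, \ref{thm:main} and \ref{thm:whe}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the cover $U_1,\dots,U_m$ and the constant $\varepsilon_0$ of Lemma \ref{lem:charts}. We may assume that $\varepsilon<\varepsilon_0$. Choose relatively compact open sets $U_i'\subset U_i$, and compactly supported functions $\chi_i:U_i'\longrightarrow[0,1]$ such that the sets $\{\chi_i=1\}$ cover $K\times M$. We perform $m$ homotopies, each moving the plane field by less than $\varepsilon/m$ in the $C^1$--norm.

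Write $(\SD,\eta)$ for the data at the beginning of the $i$th step. By Lemma \ref{lem:charts}, $\SD$ has a Heisenberg chart over $U_i$. We fix one, and let $C>0$ be the corresponding constant of Proposition \ref{prop:insertion}. Apply Proposition \ref{prop:model} with
$$P=U_i'\setminus A,\qquad v=\chi_i\,(\mu(\SD)-\eta),$$
to obtain $\varphi$ and $\zeta_s$ with $C\|R\varphi\|<\varepsilon/m$. For $N$ large, the homotopy $\SD_s$ of Proposition \ref{prop:insertion} has $C^1$--size less than $\varepsilon/m$. Define
$$\eta_s=\widehat{\zeta_s}+\big(\mu(\SD_s)-\mu(\SD)-s\,\widehat{\Rum\varphi}\big).$$
Then $\eta_0=\eta$, and $(\SD_s,\eta_s)$ is constant outside a compact subset of $P$ that does not depend on $N$. On that subset the first term is bounded away from zero, uniformly in $N$, and the second is $O(N^{-1})$. Hence $\eta_s$ has no zeroes if $N$ is large. Finally,
$$\mu(\SD_1)-\eta_1=\mu(\SD)+\widehat{\Rum\varphi}-\widehat{\zeta_1}=(1-\chi_i)\,(\mu(\SD)-\eta).$$
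The equality $\eta=\mu(\SD)$ is thus preserved wherever it held, and it is achieved on $\{\chi_i=1\}$. After $m$ steps it holds everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:whe}]
Consider a family in $\FEngel(M,Z)$, parametrised by a disc $K$, whose boundary lies in $\Engel(M,Z)$. After a homotopy of pairs, we may assume that it is smooth and that it consists of Engel structures near $\partial K$. Set $A=\partial K\times M$. Apply Proposition \ref{prop:reduction}, carrying $\eta$ along by means of (\ref{eq:bundle}), and then apply Theorem \ref{thm:main}. This pushes the family into $\Engel(M,Z)$ relative to $\partial K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:closure}]
Suppose that Engel structures $\SD_n$ converge to $\SD$ in the $C^1$--topology. For $n$ large, orthogonal projection identifies $\SD_n$ with $\SD$ and $\SD_n^\perp$ with $\SD^\perp$. Then $\kappa(\SD_n)$ converges uniformly to $\kappa(\SD)$, which is (b). By (\ref{eq:bundle}), $\mu(\SD_n)$ provides the section in (a).

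Conversely, let $\nu_n$ be nowhere vanishing sections converging uniformly to $\kappa(\SD)$. We may take them to be smooth. The constant in Proposition \ref{prop:reduction} does not depend on $\nu_n$, so we obtain nowhere integrable plane fields $\SD_n$ in $Z$ that are homotopic to $\SD$ and converge to it in the $C^1$--topology. By (a) and (\ref{eq:bundle}), each of them underlies a formal Engel structure $(\SD_n,\kappa(\SD_n),\eta_n)$. Theorem \ref{thm:main}, with $K$ a point, gives an Engel structure in $Z$ within $C^1$--distance $1/n$ of $\SD_n$.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Foliations and contact foliations}

\begin{proof}[Proof of Corollary \ref{cor:ET}]
Let $\SD$ be tangent to the foliation, so that $\kappa(\SD)=0$. Since sections can be rescaled, condition (b) in Theorem \ref{thm:closure} holds exactly when $\Hom(\Lambda^2\SD,TM/\SD)$ has a nowhere vanishing section. Given the orientations, the bundles in (a) and (b) are isomorphic to $\SD$ and $TM/\SD$. An oriented plane bundle has a nowhere vanishing section if and only if its Euler class is zero. For the last claim, let $Z$ consist of the Lagrangian planes or of the complex lines.
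\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:contactFoliation}]
Necessity follows from (\ref{eq:bundle}). For the converse, note that $\mu(\SD)=0$. The linearisation of $\mu$ at $\SD$ is therefore a well-defined linear operator $\mathcal{L}$, from sections of $T^v_\SD Z$ to sections of the bundle (\ref{eq:bundle}). It suffices to find $B$ such that $\mathcal{L}B$ has no zeroes. Indeed, a smooth path $\SD_t$ in $Z$ with initial velocity $B$ satisfies $\mu(\SD_t)=t\,\mathcal{L}B+O(t^2)$, so it is Engel for small $t>0$.

Fix finitely many Heisenberg charts of $\SD$, with sets $U_i'$ and functions $\chi_i$ as in the proof of Theorem \ref{thm:main}. We modify a pair $(B,\eta)$, with $\eta$ nowhere vanishing, starting from $B=0$. In the $i$th chart, apply Proposition \ref{prop:model} on $P=U_i'$ to $\eta$ and $v=\chi_i(\mathcal{L}B-\eta)$, obtaining $\varphi$ and $\zeta_s$. Let $B'$ be the velocity at $s=0$ of the homotopy that Proposition \ref{prop:insertion} associates to $\SD$ and $\varphi$. The class $\SO(N^{-1})$ is preserved by differentiation in $s$, so (iii) gives
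$$\mathcal{L}B'=\widehat{\Rum\varphi}+O(N^{-1}).$$
For $N$ large, $\eta'=\widehat{\zeta_1}+\mathcal{L}B'-\widehat{\Rum\varphi}$ has no zeroes, and
$$\mathcal{L}(B+B')-\eta'=(1-\chi_i)(\mathcal{L}B-\eta).$$
Replace $(B,\eta)$ by $(B+B',\eta')$. After the last chart, $\mathcal{L}B=\eta$.
\end{proof}

\subsection{Complex and Lagrangian Engel structures}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
By Theorem \ref{thm:whe}, we only need to identify the formal data. Recall that complex bundles of rank two over $M$ are classified by their Chern classes, and that $c_2(TM)$ evaluates to $\chi(M)$.

For (a), fix a Hermitian metric. Both $\SD$ and $TM$ are oriented. Hence $\nu$ is a nowhere vanishing section of $\SD^\perp$ and, by (\ref{eq:bundle}), $\eta$ is a nowhere vanishing section of $\SD$. The latter determines $\SD$. Thus $\FEngel(M,Z)$ deformation retracts onto the space of unitary framings of $TM$, and the claim follows.

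For (b), fix a compatible almost complex structure. If $\SD$ is Lagrangian, then $TM/\SD\cong\SD^*$, and so $\Hom(\Lambda^2\SD,TM/\SD)\cong\SD^*\otimes\det(\SD)\cong\SD$. The bundle (\ref{eq:bundle}) is also isomorphic to $\SD$. Formal data therefore exist if and only if some Lagrangian plane field has a nowhere vanishing section. Equivalently, $TM\cong\CC\oplus(L\otimes\CC)$ for some real line bundle $L$. The class $c_1(L\otimes\CC)$ is the integral Bockstein of $w_1(L)$, and these Bocksteins are exactly the classes in $H^2(M;\Z)$ annihilated by $2$. The condition is thus $2c_1=0$ and $c_2=0$.
\end{proof}

\subsection{First order conditions}

Theorem \ref{thm:main} also shows that the second order part of the Engel condition adds no rigidity to an open condition of first order:

\begin{corollary}
Let $\mathscr{U}$ be a $C^1$--open set of nowhere integrable plane fields in $Z$. The Engel structures in $\mathscr{U}$ form a space weakly equivalent to the space of formal Engel structures $(\SD,\kappa(\SD),\eta)$ with $\SD\in\mathscr{U}$.
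\end{corollary}

\begin{proof}
A compact family in $\mathscr{U}$ has positive $C^1$--distance to the complement of $\mathscr{U}$. Apply Theorem \ref{thm:main} with a smaller $\varepsilon$, with $K$ a disc, and with $A=\partial K\times M$.
\end{proof}

\section{Appendix: the limits of flexibility}\label{sec:appendix}

\subsection{Approximation in the $C^2$--topology}\label{ssec:C2}

Let $w$ be the circle coordinate on $\Nil\times\NS^1$. Given $\varphi=(a,b):\Nil\longrightarrow\R^2$, consider
$$\SD_\varphi=\ker\beta\cap\ker(dw+a\,dx+b\,dy).$$
This plane field is nowhere integrable and trivial as a bundle, so it is a $C^1$--limit of Engel structures. By (\ref{eq:mu}) and (\ref{eq:dgamma}), its second curvature is exactly $\Rum\varphi$. Choosing suitable functions $a(y)$ and $b(x)$, we obtain $\mu=(\sin2\pi x,\sin2\pi y)$. This section has transverse zeroes, which persist under $C^0$--small changes of $\mu$. Hence $\SD_\varphi$ is not a $C^2$--limit of Engel structures.

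The same example explains the need for the tubes. If $\varphi$ does not depend on $z$, then $\Rum\varphi$ is the differential of the function $c$ on the $2$--torus, and it must vanish somewhere.

\subsection{Invariant Engel structures}

Let $\pi:M\longrightarrow V$ be a principal circle bundle over a closed $3$-manifold. Call an Engel structure \emph{regular} if it is invariant and $\SE$ is transverse to the fibres. These are the prequantum prolongations of Y.~Mitsumatsu \cite{Mi}. Up to homotopy, they retain the contact topology of $V$ and nothing else beyond formal data:

\begin{proposition}
The space of regular Engel structures on $M$ is weakly equivalent to the space of pairs consisting of a contact structure on $V$ and a nowhere vanishing Legendrian vector field.
\end{proposition}

\begin{proof}
An invariant plane field $\SD$ that does not contain the fibre direction projects to a plane field $\xi$ on $V$, and the invariant lifts of a given $\xi$ form an affine space. The plane field $\xi$ is contact if and only if $\SD$ is nowhere integrable with $\SE$ transverse to the fibres. In that case $\xi$ orients $V$. By (\ref{eq:bundle}), an invariant $\eta$ is then a nowhere vanishing section of $\xi$.

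It remains to see that the proof of Theorem \ref{thm:main}, for $Z=\Gr_2(TM)$, can be carried out invariantly. Take $\Phi$ to be the pull-back of a family of Darboux charts of $\xi$, and $\alpha$ the connection form with kernel $\SE$. Apply Proposition \ref{prop:model} over open subsets of $K\times V$, and take $p=0$ in Proposition \ref{prop:insertion}. Every step is then invariant. It also leaves $\xi$ unchanged, so the same maps $\Phi$ can be used throughout.
\end{proof}

For instance, the standard contact structure on $\NS^3$ is homotopic, as a plane field, to a positive overtwisted one \cite{El}. By Bennequin's theorem \cite{Be} and Gray stability, the two are not homotopic through contact structures. They give rise to regular Engel structures that are formally homotopic, and hence Engel homotopic, but that are not homotopic through regular Engel structures.

\end{document}
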